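# Edge subdivisions suffice: strong factorization for flag complexes and PL maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every piecewise linear map between finite simplicial complexes becomes simplicial after edge subdivisions of its source and target. In particular, any two PL homeomorphic complexes have a common refinement by edge subdivisions, as conjectured by Lutz and Nevo. This strengthens both their theorem on flag complexes and the Adiprasito–Pak theorem on common stellar subdivisions. We also determine exactly which common edges of two triangulations can be left undivided. For flag triangulations, all common simplices can be kept.

## 1. Introduction

Complexes are finite, except in Corollary 5.3. An *edge subdivision* is a stellar subdivision at an interior point of an edge. Its combinatorial type does not depend on the point. An *edge refinement* of a complex is the result of a finite sequence of edge subdivisions, with no inverse moves. A complex is *flag* if every clique of its graph is a face.

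### Previous results

Alexander [Al] proved that PL homeomorphic complexes are connected by a sequence of edge subdivisions and their inverses. The main theorem of Lutz and Nevo [LN, Theorem 1.2] says that if both complexes are flag, then all complexes in the sequence can be taken to be flag. Their sequence may alternate between subdivisions and inverse subdivisions many times.

Lutz and Nevo conjectured that any two PL homeomorphic complexes have a common edge refinement [LN, Conjecture 1.4]. They proved this when one complex is obtained from the other by a single stellar subdivision. Da Silva and Karu [DK] describe a related algorithm whose termination is conjectural.

The strongest general result in this direction is due to Adiprasito and Pak [AP]. They proved that two triangulations of a polyhedron have a common iterated *stellar* subdivision, and hence that PL homeomorphic complexes have isomorphic stellar subdivisions. Iannella and Weinstein [IW] extended this to locally finite complexes. Tschinkel and Zhang [TZ] proved the unimodular version, Oda's conjecture, for three-dimensional fans, which correspond to two-dimensional complexes.

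The construction in [AP] subdivides faces of all dimensions. A stellar subdivision at a face of dimension at least two never produces a flag complex, because the vertices of that face remain a clique. Replacing each such step by edge moves as in [LN] brings back the inverse moves. So these results do not give the Lutz–Nevo conjecture.

### New results

**Theorem A.** *Let $K$ and $L$ be simplicial complexes and let $f:|K|\to|L|$ be any PL map. There are edge refinements $K'$ of $K$ and $L'$ of $L$ such that $f:K'\to L'$ is simplicial.*

The map $f$ is not perturbed. The case of a homeomorphism proves the Lutz–Nevo conjecture in all dimensions.

**Theorem B.** *Two simplicial complexes $\Delta$ and $\Gamma$ are PL homeomorphic if and only if there are sequences of edge subdivisions*
$$\Delta=\Delta_0\to\Delta_1\to\dots\to\Delta_s\;\cong\;\Gamma_t\leftarrow\dots\leftarrow\Gamma_1\leftarrow\Gamma_0=\Gamma .$$
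*The isomorphism can be taken to be any prescribed PL homeomorphism. If $\Delta$ and $\Gamma$ are flag, then so are all $\Delta_i$ and $\Gamma_j$.*

Thus in the Lutz–Nevo theorem all subdivisions can precede all inverse subdivisions, and in the Adiprasito–Pak theorem edges suffice. We also prove a sharp relative version. By a triangulation of a polyhedron in $\mathbb R^N$ we mean a geometric simplicial complex with that support.

**Theorem C.** *Let $A$ and $B$ be triangulations of the same polyhedron, and let $G$ be a set of common edges. The following are equivalent.*

1. *$A$ and $B$ have a common edge refinement in which no edge of $G$ is subdivided.*
2. *The simplices of positive dimension with all their edges in $G$ are the same in $A$ and in $B$.*

*In particular, two flag triangulations of a polyhedron have a common edge refinement that contains all their common simplices.*

Section 5 also derives a relative form of the Adiprasito–Pak theorem and a version for locally finite triangulations. We need the freedom to subdivide an edge at points other than its midpoint, so these results do not prove Oda's unimodular conjecture.

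### Method

Several ideas come from [AP]: making the radial projection from a point simplicial, shedding vertices towards that point, using regular triangulations, and treating simplices one at a time as cones over their boundaries.

The new step is to prove the statement for *all maps*, by induction on the dimension of the *target*. Making a radial projection simplicial is then an instance of the induction hypothesis. A coning lemma for non-injective maps (Lemma 3.2) closes the induction using only edge subdivisions. The proof is self-contained and does not use the theorems of [Al], [LN] or [AP].

## 2. Preliminaries

We work with fans, so that radial projections become linear maps.

A *fan* $K$ in a finite-dimensional real vector space is a finite nonempty set of simplicial cones, closed under taking faces, any two of which meet in a common face. We call its members *faces* and their union $|K|$ its *support*. *Vertices* are one-dimensional faces and *edges* are two-dimensional faces. We name a vertex by a generating vector, which we may rescale by a positive factor. A geometric complex in $\mathbb R^N$ is identified with the fan of cones over its copy in $\mathbb R^N\times\{1\}$.

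Juxtaposition, as in $ab$ or $v\tau$, denotes the cone spanned by the listed vectors and cones. We use the following notation.

- $K|_X$ is the subfan of faces contained in a set $X$.
- $K-v$ is the subfan of faces not containing the vertex $v$.
- $\operatorname{lk}_Kv=\{\tau\in K-v: v\tau\in K\}$.
- $v*M=M\cup\{v\tau:\tau\in M\}$, when this is a fan in which $v$ is a vertex with link $M$.
- $\partial\sigma$ is the union of the proper faces of $\sigma$.

The *subdivision of the edge $ab$ at $x=a+b$* replaces each face $ab\rho$, where $a,b\notin\rho$, by the three faces $ax\rho$, $bx\rho$ and $x\rho$. By rescaling $a$ and $b$, any relative interior point of $ab$ can serve as $x$. Two facts follow directly from the definition.

**(F1)** Subdividing an edge of $K$ changes a subfan $M$ by the same subdivision if the edge belongs to $M$, and leaves $M$ unchanged otherwise. In particular, any sequence of edge subdivisions of $M$ can be performed in $K$.

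**(F2)** Let $v$ be a vertex of $K$, and suppose a sequence of edge subdivisions turns $K-v$ into $D$. Performed in $K$, it gives the fan
$$K'=D\cup\big(v*D|_{|\operatorname{lk}_Kv|}\big),$$
and $K'-v=D$. In particular, edge subdivisions that turn $M$ into $M'$ turn $v*M$ into $v*M'$.

A map $f$ from $|K|$ to a vector space is *admissible* if it is linear on each face and $f(x)\ne0$ for $x\neq0$. It is *simplicial* from $K$ to a fan $L$ if, in addition, it maps each face onto a face of $L$. Equivalently, it maps the vertices of each face to vertices of a single face of $L$.

The first lemma is classical.

**Lemma 2.1 (cutting).** *Let $K$ be a fan.*

*(a) Given finitely many linear forms, $K$ has an edge refinement such that none of the forms changes sign on any face.*

*(b) Given polyhedral cones $P_1,\dots,P_r$, $K$ has an edge refinement in which each $P_i\cap|K|$ is a union of faces.*

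*Both properties persist under further edge subdivisions.*

*Proof.* Persistence is clear, so in (a) we may treat one form $\ell$ at a time. If an edge $ab$ has $\ell(a)>0>\ell(b)$, subdivide it where $\ell$ vanishes. Every new edge contains the new vertex, so the number of such edges decreases. Repeating this proves (a).

For (b), write each $P_i$ as an intersection of half-spaces $\{\ell\ge0\}$ and apply (a) to all these forms. If $\ell$ does not change sign on $\tau$, then $\tau\cap\{\ell\geq0\}$ is a face of $\tau$. Hence so is $\tau\cap P_i$. ∎

Fix generators for the vertices of $K$. For a nonzero face $\sigma$, let $b_\sigma$ be the sum of its generators. The barycentric subdivision $\operatorname{br}K$ consists of the cones $b_{\sigma_1}\cdots b_{\sigma_k}$ with $\sigma_1\subsetneq\dots\subsetneq\sigma_k$. The next lemma is [LN, Proposition 3.1]; we include a short proof.

**Lemma 2.2.** *$\operatorname{br}K$ is an edge refinement of $K$.*

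*Proof.* Induct on the number of vertices, and choose a vertex $v$. By induction and (F2), edge subdivisions turn $K$ into
$$\operatorname{br}(K-v)\cup \big(v*\operatorname{br}(\operatorname{lk}_Kv)\big).$$
For the nonzero faces $\tau\in\operatorname{lk}_Kv$, in order of nonincreasing dimension, subdivide the edge $vb_\tau$ at $v+b_\tau=b_{v\tau}$. For a chain $\{0\}=\tau_0\subsetneq\tau_1\subsetneq\dots\subsetneq\tau_k$ in the link, this cuts $vb_{\tau_1}\cdots b_{\tau_k}$ into the cones
$$b_{\tau_1}\cdots b_{\tau_j}\,b_{v\tau_j}\cdots b_{v\tau_k}\qquad(0\le j\le k).$$
These belong to $\operatorname{br}K$. The resulting fan is therefore a subfan of $\operatorname{br}K$ with the same support, so it equals $\operatorname{br}K$. ∎

**Lemma 2.3 (lifting).** *If $f:K\to L$ is simplicial and $L'$ is an edge refinement of $L$, then $K$ has an edge refinement $K'$ such that $f:K'\to L'$ is simplicial.*

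*Proof.* We may assume that $L'$ arises by subdividing one edge $ab$ at $x$. In any order, subdivide every edge of $K$ whose endpoints map to $a$ and $b$, at the preimage of $x$. All new vertices map to $x$. So the resulting fan $K'$ has no edge whose endpoints map to $a$ and $b$.

Let $\tau'\in K'$ lie in $\tau\in K$. If $f(\tau)$ does not contain $ab$, then $\tau$ was not subdivided and $f(\tau')\in L'$. Otherwise write $f(\tau)=ab\rho$. The vertices of $\tau'$ map to $a$, $b$, $x$ or vertices of $\rho$, and $a$ and $b$ do not both occur. So they all map to vertices of $ax\rho$, or all to vertices of $bx\rho$. ∎

Let $\varphi:|Y|\to\mathbb R$ be linear on each face of a fan $Y$. We call $\varphi$ *strictly convex on $Y$* if every face $\tau$ has a *supporting form*, that is, a linear form $\lambda_\tau$ with
$$\varphi=\lambda_\tau\ \text{ on }\tau,\qquad \varphi>\lambda_\tau\ \text{ on }|Y|\setminus\tau .$$
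It suffices to check these conditions at the vertices of $Y$. A fan is *regular* if it has a strictly convex function. Statements like the next one are well known; compare [DP] and [AI].

**Lemma 2.4.** *Every fan $Y$ has an edge refinement $Y_0$ such that $Y_0$ and all its edge refinements are regular.*

*Proof. Step 1.* We show that every edge refinement $Y'$ of $Y$ carries a function $\psi$ that is strictly convex on $Y'|_\sigma$ for each $\sigma\in Y$.

For $Y'=Y$, take $\psi=0$. A supporting form for $\tau\subseteq\sigma$ takes the value $0$ at the vertices of $\tau$ and $-1$ at the other vertices of $\sigma$.

Suppose $\psi$ works for $Y'$, and let $Y''$ arise by subdividing $ab$ at $x=a+b$. Let $\chi$ be linear on the faces of $Y''$, with value $-1$ at $x$ and $0$ at all other vertices. Take $\tau\in Y''|_\sigma$, and let $\rho$ be the smallest face of $Y'$ containing $\tau$. There is a linear form $\nu$ with $\chi=\nu$ on $\tau$ and $\chi>\nu$ on $\rho\setminus\tau$:

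- If $\tau=\rho$, take $\nu=0$.
- Otherwise $\rho$ contains $ab$. Let $\alpha,\beta$ be the coordinates on $\rho$ corresponding to $a,b$, so that $\chi=\max(-\alpha,-\beta)$ on $\rho$. The face $\tau$ is cut out of $\rho$ by $\alpha\ge\beta$, by $\alpha\le\beta$, or by $\alpha=\beta$. Take $\nu=-\beta$, $-\alpha$, or $-(\alpha+\beta)/2$, respectively.

Let $\lambda_\rho$ be a supporting form of $\rho$ for $\psi$ on $Y'|_\sigma$. For $\delta>0$, the function $(\psi-\lambda_\rho)+\delta(\chi-\nu)$ vanishes on $\tau$ and is positive on $\rho\setminus\tau$. For small $\delta$ it is also positive at the vertices of $Y''$ in $\sigma\setminus\rho$. There are finitely many pairs $(\tau,\sigma)$, so $\psi+\delta\chi$ works for $Y''$ when $\delta$ is small.

*Step 2.* Choose linear forms $\ell_1,\dots,\ell_r$ such that each $\sigma\in Y$ has the form $\{\ell_i\ge0\text{ for all }i\in I_\sigma\}$. Apply Lemma 2.1(a) to these forms to obtain $Y_0$. Let $Y'$ be $Y_0$ or any edge refinement of it, and take $\psi$ from Step 1. The function $\Phi=\sum_i|\ell_i|$ is linear on each face of $Y'$.

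Given $\tau\in Y'$, choose $\sigma\in Y$ containing it. Let $\varepsilon_i\in\{0,\pm1\}$ be the sign of $\ell_i$ on the relative interior of $\tau$, and put $\Lambda=\sum_i\varepsilon_i\ell_i$. Then $\Phi-\Lambda$ is nonnegative and vanishes on $\tau$. It is positive outside $\sigma$, because $\varepsilon_i\ge0$ for $i\in I_\sigma$.

Let $\lambda$ be a supporting form of $\tau$ for $\psi$ on $Y'|_\sigma$. For small $\delta>0$, the function $(\Phi-\Lambda)+\delta(\psi-\lambda)$ vanishes on $\tau$ and is positive at all vertices of $Y'$ outside $\tau$. Hence $\Phi+\delta\psi$ is strictly convex on $Y'$ for small $\delta$. ∎

## 3. Shedding

The following definition is a variant of the directed sheddings of [AP].

**Definition 3.1.** Let $q$ be a vertex of a fan $Y$. Recursively, $Y$ is *$q$-sheddable* if one of the following holds.

(i) $q\tau\in Y$ for every $\tau\in Y$.

(ii) There are vertices $w,w'$ of $Y$ such that:

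- the cone $wq$ is simplicial and two-dimensional, and $w'$ lies in its relative interior;
- $w'\tau\in Y$ for every face $\tau$ containing $w$;
- $Y-w$ is $q$-sheddable.

The next lemma places no restriction on the dimension of $M$ or of the fibres of $f$.

**Lemma 3.2 (coning).** *Let $f$ be admissible on a fan $c*M$, with $f(c)=q$. Suppose that $f:M\to Y$ is simplicial and that $Y$ is $q$-sheddable. Then subdivisions of edges containing $c$ turn $c*M$ into a fan $N$ such that $f:N\to Y$ is simplicial.*

*Proof.* Induct on the number of vertices of $Y$. In case (i), take $N=c*M$.

In case (ii), rescale $w$ and $w'$ so that $w'=w+q$. We use a second induction, on the number of vertices of $M$ that map to $w$. If there are none, then $f:M\to Y-w$ is simplicial, and the first induction hypothesis applies.

Otherwise choose a vertex $u$ of $M$, scaled so that $f(u)=w$. Subdivide the edge $cu$ at $u'=u+c$, and call the result $N_1$. Then $f(u')=w'$.

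The fan $N_1-c$ consists of $M$ and the faces $u'\rho$ and $uu'\rho$ for $\rho\in\operatorname{lk}_Mu$. Since $f(u\rho)$ is a face of $Y$ containing $w$, condition (ii) gives
$$f(uu'\rho)=w'f(u\rho)\in Y .$$
Hence $f:N_1-c\to Y$ is simplicial.

The link $M_1$ of $c$ in $N_1$ is obtained from $M$ by replacing $u$ with $u'$. It is a subfan of $N_1-c$, so it maps simplicially to $Y$. It has one fewer vertex mapping to $w$. Apply the second induction hypothesis to $c*M_1$, and perform the resulting subdivisions in
$$N_1=(N_1-c)\cup(c*M_1).$$
All subdivided edges contain $c$, so the faces of $N_1-c$ are not changed. The result therefore maps simplicially to $Y$. ∎

**Lemma 3.3 (a criterion for shedding).** *Let $Y$ be a regular fan with convex support in a vector space $V$. Let $q$ be a vertex and let $\pi:V\to V/\mathbb Rq$ be the projection. If $\pi$ is simplicial from $Y-q$ to some fan, then $Y$ is $q$-sheddable.*

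*Proof.* Call a vertex *far* if it is neither $q$ nor adjacent to $q$. Call an edge $uu'$ *radial, with tail $u$,* if $u'=u+q$ after rescaling $u$ and $u'$.

Distinct faces of a fan have disjoint relative interiors. It follows that every tail is far, and that each vertex is the tail of at most one radial edge.

**Claim.** *For every $\tau\in Y$, either $q\tau\in Y$, or some face $\tilde\tau\supseteq\tau$ contains a radial edge whose tail lies in $\tau$.*

To prove the claim, take $x$ in the relative interior of $\tau$. By convexity, $x+\varepsilon q\in|Y|$ for $\varepsilon>0$. Choose $\varepsilon$ so small that every face containing $x+\varepsilon q$ contains $x$. Let $\tilde\tau$ be the smallest face containing $x+\varepsilon q$. Then $\tau\subseteq\tilde\tau$, and $q$ lies in the linear span of $\tilde\tau$.

If $q\in\tilde\tau$, then $q\tau\in Y$. Otherwise $\tilde\tau\in Y-q$, and $\pi$ is not injective on its span. Since $\pi$ is simplicial, two vertices $u,u'$ of $\tilde\tau$ map to the same ray. After rescaling and possibly interchanging them, $u'=u+q$.

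In the basis given by the vertices of $\tilde\tau$, the $u$-coordinate of $x+\varepsilon q$ is positive. So is the $u$-coordinate of
$$x=(x+\varepsilon q)+\varepsilon u-\varepsilon u'.$$
Thus $u\in\tau$, which proves the claim.

Applied to a far vertex $w$, the claim shows that $w$ is the tail of a radial edge, which we denote by $ww'$.

Fix a strictly convex function $\varphi$ on $Y$, with supporting forms $\lambda_\rho$. For a far vertex $w$, scale $w$ and $w'$ so that $w'=w+q$, and set
$$s(w)=\varphi(w')-\varphi(w).$$
With the vector $q$ fixed, this scaling is unique. For every face $\rho$ containing $w$, we have $s(w)-\lambda_\rho(q)=\varphi(w')-\lambda_\rho(w')$. Therefore
$$s(w)\ge\lambda_\rho(q),\quad\text{with equality if and only if }w'\in\rho. \tag{1}$$

Suppose that $w'$ is also far. Its radial edge $w'w''$ continues towards $q$, so $w''\notin ww'$. Applying (1) to both $w$ and $w'$, with $\rho=ww'$, gives
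$$s(w')>\lambda_{ww'}(q)=s(w). \tag{2}$$

Now delete the far vertices of $Y$ in order of nondecreasing $s$. Consider the moment when $w$ is to be deleted. The current fan $Z$ consists of all faces of $Y$ whose vertices remain. The vertex $w'$ remains, either because it is not far or by (2).

Let $\tau\in Z$ contain $w$. Since $w$ is far, $q\tau\notin Y$. The claim gives a face $\tilde\tau\supseteq\tau$ of $Y$ containing a radial edge $uu'$ with $u\in\tau$. The vertex $u$ is far and has not been deleted, so $s(u)\ge s(w)$. On the other hand, (1) gives
$$s(w)\ge\lambda_{\tilde\tau}(q)=s(u).$$
So equality holds, and (1) shows that $w'\in\tilde\tau$. Thus $w'\tau$ is a face of $Y$, and hence of $Z$. Each deletion is therefore a step of type (ii).

At the end no far vertex remains. By the claim, every remaining face $\tau$ satisfies $q\tau\in Y$, and this face also remains. So the final fan satisfies (i). ∎

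## 4. Proofs of Theorems A and B

We prove the following two statements together. A convex cone is *pointed* if it contains no line.

**$(M_n)$** Let $K$ be any fan, let $L$ be a fan whose faces have dimension at most $n$, and let $f:|K|\to|L|$ be admissible. Then $K$ and $L$ have edge refinements between which $f$ is simplicial.

**$(S_n)$** Let $Y$ be a fan whose support is a pointed convex cone of dimension at most $n$, and let $0\ne q\in|Y|$. Then $Y$ has an edge refinement that has $q$ as a vertex and is $q$-sheddable.

**Theorem 4.1.** *$(M_n)$ holds for all $n\ge0$, and $(S_n)$ holds for all $n\geq1$.*

*Proof.* In $(M_0)$, admissibility forces $|K|=|L|=\{0\}$, so there is nothing to prove. Let $n\ge1$.

**$(M_{n-1})$ implies $(S_n)$.** Let $V$ be the linear span of $|Y|$. By Lemma 2.1(b), applied to the ray through $q$, we may assume that $q$ is a vertex of $Y$. By Lemma 2.4, we may also assume that $Y$ and all its edge refinements are regular.

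The projection $\pi:V\to V/\mathbb Rq$ is admissible on $Y-q$. Indeed, $q\notin|Y-q|$, and $-q\notin|Y|$ because $|Y|$ is pointed.

Let $L$ be the fan of coordinate orthants for some basis of $V/\mathbb Rq$. Its faces have dimension at most $n-1$. By $(M_{n-1})$, some edge refinement $D$ of $Y-q$ maps simplicially under $\pi$ to an edge refinement of $L$.

Perform the same subdivisions in $Y$. The resulting fan $Y'$ is regular, and $Y'-q=D$ by (F2). By Lemma 3.3, $Y'$ is $q$-sheddable.

**$(S_n)$ implies $(M_n)$.** List the nonzero faces $\sigma_1,\dots,\sigma_m$ of $K$ in order of nondecreasing dimension. Put $X_i=\{0\}\cup\sigma_1\cup\dots\cup\sigma_i$ and $c_i=b_{\sigma_i}$. Then
$$\partial\sigma_i\subseteq X_{i-1},\qquad X_i\cap\sigma_j\subseteq\partial\sigma_j\quad\text{for }j>i. \tag{3}$$

By Lemma 2.1(b), we may assume that each cone $P_i=f(\sigma_i)$ is a union of faces of $L$. In particular, $\dim P_i\le n$. The cone $P_i$ is pointed, since $f(x)+f(y)=f(x+y)\ne0$ for nonzero $x,y\in\sigma_i$.

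For $0\le i\le m$ we construct edge refinements $K_i$ of $K$ and $L_i$ of $L$ with two properties:

- $(a_i)$ The map $f:K_i|_{X_i}\to L_i$ is simplicial.
- $(b_i)$ For every $j>i$, we have $K_i|_{\sigma_j}=c_j*(K_i|_{\partial\sigma_j})$.

We will use the following observation:

$$\text{subdividing an edge contained in }X_i\text{ preserves }(b_i). \tag{4}$$

Indeed, let $j>i$. If the edge is not contained in $\sigma_j$, then nothing changes in $\sigma_j$. If it is contained in $\sigma_j$, then it lies in $\partial\sigma_j$ by (3), and (F2) applies.

Start with $K_0=\operatorname{br}K$ and $L_0=L$, using Lemma 2.2. Properties $(a_0)$ and $(b_0)$ hold. Given $K_{i-1}$ and $L_{i-1}$, put $q=f(c_i)$ and take three steps.

1. Apply $(S_n)$ to $L_{i-1}|_{P_i}$ and $q$, and perform the subdivisions in $L_{i-1}$. This gives $L_i$ such that $Y=L_i|_{P_i}$ is $q$-sheddable.

2. Apply Lemma 2.3 to the simplicial map $K_{i-1}|_{X_{i-1}}\to L_{i-1}$ and the refinement $L_i$. Perform the subdivisions in $K_{i-1}$, and call the result $\widehat K$. Then $f:\widehat K|_{X_{i-1}}\to L_i$ is simplicial. By (4), $\widehat K$ still satisfies $(b_{i-1})$.

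3. In particular, $\widehat K|_{\sigma_i}=c_i*M$ with $M=\widehat K|_{\partial\sigma_i}$. Since $\partial\sigma_i\subseteq X_{i-1}$ and $f(\partial\sigma_i)\subseteq P_i$, the map $f:M\to Y$ is simplicial. Apply Lemma 3.2 to $c_i*M$, and perform the subdivisions in $\widehat K$. Call the result $K_i$.

The edges subdivided in step 3 contain $c_i$, which is not in $X_{i-1}$. So that step changes nothing in $X_{i-1}$, and it makes $f$ simplicial on $\sigma_i$. This proves $(a_i)$. These edges lie in $\sigma_i\subseteq X_i$, so $(b_i)$ holds by (4).

Finally, $(a_m)$ says that $f:K_m\to L_m$ is simplicial. ∎

**Proof of Theorem A.** Regard $K$ and $L$ as fans, and extend $f$ homogeneously. The extension preserves the last coordinate, so it sends nonzero vectors to nonzero vectors.

Since $f$ is PL, the support of $K$ is covered by finitely many polyhedral cones on each of which $f$ is linear. By Lemma 2.1(b), after an edge refinement each of these cones is a union of faces. Each face then lies in one of the cones, so $f$ is admissible. Apply Theorem 4.1 and intersect with the hyperplanes at height one. ∎

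**Proof of Theorem B.** Complexes with isomorphic subdivisions are PL homeomorphic. Conversely, apply Theorem A to a PL homeomorphism. A simplicial map that is a homeomorphism is an isomorphism of complexes.

It remains to recall why subdividing an edge $ab$ at $x$ preserves flagness [LN, Section 5]. A clique $Q$ of the new graph does not contain both $a$ and $b$. If $x\notin Q$, then $Q$ is an old face that was not subdivided. If $x\in Q$, then $\rho=Q\setminus\{a,b,x\}$ is a clique of common neighbours of $a$ and $b$. So $ab\rho$ was a face, and $Q$ lies in $ax\rho$ or $bx\rho$. ∎

## 5. Keeping a common subcomplex

A subfan $C$ of $A$ is *induced* if it contains every face of $A$ whose vertices all belong to $C$. If we subdivide an edge that is not in $C$, then $C$ remains an induced subfan, because every new face contains the new vertex.

**Proposition 5.1.** *Let $A$ and $B$ be fans with the same support, and let $C$ be an induced subfan of both. Then $A$ and $B$ have a common edge refinement obtained without subdividing any edge of $C$.*

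*Proof.* Induct on the number of vertices of $C$.

If $C$ has no vertices, apply Theorem 4.1 to the identity map. It gives edge refinements $A'\subseteq B'$ with the same support, so $A'=B'$.

Otherwise choose a vertex $v$ of $C$, and let $\pi$ be the projection along $\mathbb Rv$. We first make the links of $v$ equal, and then remove $v$. Throughout, $A$ and $B$ denote the current fans.

*Step 1: matching the projected links.* The projection $\pi$ maps $\operatorname{lk}_Av$ isomorphically, and linearly on each face, onto the usual quotient fan $A/v$. Its support is
$$\{\pi(y): v+\varepsilon y\in|A|\text{ for all small }\varepsilon>0\}.$$
Hence $A/v$ and $B/v$ have the same support.

Suppose a face $\tau$ of $\operatorname{lk}_Av$ has all its vertices in $C$. Then $v\tau\in C$, since $C$ is induced, so $\tau\in\operatorname{lk}_Cv$. The same holds for $B$. This has two consequences:

- $C/v$ is induced in both $A/v$ and $B/v$.
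- Every edge of $C$ lying in either link belongs to $\operatorname{lk}_Cv$.

The fan $C/v$ has fewer vertices than $C$. By induction, $A/v$ and $B/v$ have a common edge refinement $E$ that keeps $C/v$. Transfer the two sequences of subdivisions to the links, and perform them in $A$ and $B$. No edge of $C$ is subdivided, and by (F2) we now have $A/v=B/v=E$.

*Step 2: matching the links.* For each vertex of $E$, let $a$ and $b$ be the corresponding vertices of $\operatorname{lk}_Av$ and $\operatorname{lk}_Bv$. Scale them so that $b=a+tv$ with $t\in\mathbb R$.

If $t>0$, subdivide the edge $va$ of $A$ at $b$. If $t<0$, subdivide the edge $vb$ of $B$ at $a$. The subdivided edge is not in $C$: otherwise it would be an edge of both fans, forcing $t=0$.

Each such move replaces one vertex of one link and leaves $E$ unchanged. After treating all vertices of $E$, we have $\operatorname{lk}_Av=\operatorname{lk}_Bv=:H$.

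*Step 3: removing $v$.* Now $A$ and $B$ have the same faces containing $v$. Removing their relative interiors from the common support shows that $|A-v|=|B-v|$. The fan $C-v$ is induced in both $A-v$ and $B-v$. By induction, these two fans have a common edge refinement $D$ that keeps $C-v$.

Perform the corresponding subdivisions in $A$ and $B$. No edge of $C$ is subdivided, and by (F2) both fans become $D\cup(v*D|_{|H|})$. ∎

**Proof of Theorem C.** Call a simplex of positive dimension a *$G$-simplex* if all its edges are in $G$.

Subdividing an edge outside $G$ destroys no $G$-simplex. It also creates none, since every new simplex contains the new vertex. So the first condition implies the second.

Conversely, assume the second condition. Let $C$ be the common subcomplex formed by the $G$-simplices and their vertices. In each of $A$ and $B$, subdivide once every edge that is not in $G$ and has both endpoints in $C$. Afterwards, every simplex of positive dimension with all its vertices in $C$ is a $G$-simplex. So $C$ is induced in both complexes, and Proposition 5.1 gives the first condition.

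If $A$ and $B$ are flag, then in each of them the $G$-simplices are exactly the simplices spanned by cliques of $G$ with at least two vertices. So the second condition holds automatically. Taking $G$ to be the set of all common edges proves the last assertion. ∎

The last assertion fails without flagness. For example, take a triangle and its stellar subdivision at an interior point, with $G$ the three boundary edges. If general stellar subdivisions are allowed, there is no obstruction.

**Corollary 5.2.** *Any two triangulations $A,B$ of a polyhedron have a common iterated stellar subdivision that contains $A\cap B$.*

*Proof.* Put $C=A\cap B$. As long as $A$ has a simplex that is not in $C$ but has all its vertices in $C$, perform a stellar subdivision at that simplex. This keeps $C$ and decreases the number of such simplices. Do the same in $B$, and apply Proposition 5.1. ∎

For subsets of Euclidean space we also obtain an edge version of the theorem of [IW]. As in that paper, we exhaust the space by finite subcomplexes.

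**Corollary 5.3.** *Let $A$ and $B$ be locally finite triangulations of a set $P\subseteq\mathbb R^N$. There are sequences of edge subdivisions of $A$ and of $B$ with the same limit, such that each compact subset of $P$ contains only finitely many new vertices.*

*Proof.* Enumerate the simplices $\sigma_1,\sigma_2,\dots$ of the original complex $A$, and put $C_0=\emptyset$. Suppose that, after finitely many edge subdivisions, $A$ and $B$ have a finite common induced subcomplex $C_i$ covering $\sigma_1,\dots,\sigma_i$.

Put $Z=|C_i|\cup\sigma_{i+1}$. Choose a finite subcomplex of $A$ whose support $Q$ contains every simplex of $A$ or $B$ that meets $Z$. The simplices of $B$ that meet $Q$ but are not contained in it generate a finite subcomplex disjoint from $Z$. Applying Lemma 2.1(b) to that subcomplex makes $Q$ a union of simplices of $B$, without changing $C_i$.

Apply Proposition 5.1 to $A|_Q$, $B|_Q$ and $C_i$, and perform the subdivisions in $A$ and $B$. Every simplex meeting $Z$ still lies in $Q$, where the two complexes now agree. So the vertices lying in $Z$ induce the same finite subcomplex $C_{i+1}$ in both. It contains $C_i$ and covers $\sigma_{i+1}$.

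No $C_i$ is subdivided at a later stage, and each compact subset of $P$ lies in some $|C_i|$. The common limit is $\bigcup_iC_i$. ∎

**Remark 5.4 (rational fans).** If the fans and maps are rational, then all new vertices can be chosen rational. One chooses rational forms in Lemmas 2.1 and 2.4, rational generators in Lemma 2.2, and rational bases for the orthant fans in Section 4. The other subdivision points in Theorem 4.1 and Proposition 5.1 are determined by rational linear equations. Thus two simplicial rational fans with the same support have a common refinement by star subdivisions at rational rays in two-dimensional cones. In toric terms, the weighted strong factorization of [AP] can be carried out with all centres of codimension two.

## References

[AI] K. A. Adiprasito and I. Izmestiev, *Derived subdivisions make every PL sphere polytopal*, Israel J. Math. 208 (2015).

[AP] K. A. Adiprasito and I. Pak, *All triangulations have a common stellar subdivision*, Invent. Math., to appear; arXiv:2404.05930.

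[Al] J. W. Alexander, *The combinatorial theory of complexes*, Ann. of Math. 31 (1930), 292–320.

[DK] S. Da Silva and K. Karu, *On Oda's strong factorization conjecture*, Tohoku Math. J. 63 (2011); arXiv:0911.4693.

[DP] C. De Concini and C. Procesi, *Complete symmetric varieties II: Intersection theory*, Adv. Stud. Pure Math. 6 (1985).

[IW] M. Iannella and V. Weinstein, *Alexander's conjecture for infinite simplicial complexes*, arXiv:2607.01349.

[LN] F. H. Lutz and E. Nevo, *Stellar theory for flag complexes*, Math. Scand. 118 (2016); arXiv:1302.5197.

[TZ] Y. Tschinkel and Z. Zhang, *Oda's conjecture in dimension 3*, arXiv:2612.15257.
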